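\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Closing geodesics in a H\"older topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closing lemma for Riemannian geodesic flows in dimension $n\ge4$, for perturbations of the metric which are small in $C^{2,\alpha}$, where $\alpha=\alpha(n)>0$. A generic metric in each conformal class has a transitive geodesic flow and a sequence of closed geodesics which equidistributes in the unit tangent bundle.
\end{abstract}
\maketitle

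\section{Introduction}

C. Pugh \cite{Pu} proved that a nonwandering point of a flow can be made periodic by a $C^1$-small change of the vector field. Pugh and C. Robinson extended this to Hamiltonian flows, and left the case of geodesic flows open \cite[\S10]{PR}. There are two obstacles. A change of the metric cannot be localized in phase space, since it affects every geodesic which crosses its support. Also, one derivative is lost, so that the analogue of Pugh's theorem concerns $C^2$-small changes of the metric.

L. Rifford \cite{Ri} closed geodesics by $C^1$-small changes of the metric. On surfaces much more is known. K. Irie \cite{Ir} used embedded contact homology to show that closed geodesics are dense in the surface for a $C^\infty$-generic metric. Very recently X. Liu and R. Ures \cite{LU}, and X. Li and Y. Li \cite{LL}, proved the $C^\infty$ closing lemma in the unit tangent bundle of a surface. These methods are two-dimensional. In higher dimensions the $C^2$ problem is recorded as open in \cite[\S3.3]{Ir2} and \cite[\S1]{LU}.

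In this paper we solve the problem in all dimensions $n\ge4$, in a topology $C^{2,\alpha}$ which is finer than $C^2$. The corresponding change of the vector field is small in $C^{1,\alpha}$, which is beyond the range of Pugh's method. We also obtain generic transitivity, which C. Bonatti and S. Crovisier \cite{BC} proved for conservative diffeomorphisms in the $C^1$ topology. The statements are in \S6. Our exponent $\alpha$ is small, and we do not treat $n=3$ or the $C^3$ topology.

The proof has two parts. A random walk produces a long closed curve with small geodesic curvature, which rarely comes close to itself. A variational argument then turns this curve into a closed geodesic of a conformal metric.

Several ingredients are adapted from known ones. Proposition \ref{tame} is a quantitative bumpy metric theorem \cite{An}, in the spirit of Y. Yomdin \cite{Yo} and V. Kaloshin and B. Hunt \cite{KH}; its proof uses the eigenvalue count of F. Wegner \cite{We}. In \S4 we use Nash's argument for non-reversible chains \cite{DS}, an inequality of Fefferman--Phong type \cite{Fe}, and the usual Feynman--Kac bound. In \S5 a separation theorem yields a Lyapunov inequality, a device due to S. Schwartzman \cite{Sc}; see also \cite{FKLZ}. Random perturbations of diffeomorphisms are used for another purpose in \cite{TL}. We prove the versions that we need.

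\section{Definitions}

Let $(M,g_0)$ be a closed connected smooth Riemannian manifold of dimension $n\ge4$. A smooth metric $e^ug_0$ is \emph{admissible} if $u$ lies in a fixed small neighborhood of $0$ in $C^{10}$. After scaling $g_0$, all admissible metrics have injectivity radius greater than $200$.

We identify the unit tangent bundles of conformal metrics with the bundle $\pi:S\to M$ of tangent rays. Put $d=2n-2$, so that $\dim S=d+1$. The geodesic flow is $\varphi_t$, the Liouville probability measure is $m$, and $-x$ is the ray opposite to $x$. A closed curve defines a probability measure on $S$, namely normalized arclength on its tangent lift.

The letter $C$ denotes constants which are uniform over admissible metrics. The letter $c$ denotes \emph{exponents which depend only on $n$}. Both may change from line to line. The parameter $\eta$ is small, $K$ is large, and $L=\log(1/\eta)$.

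\begin{definition}\label{sparse}
Fix $A\ge1$ and $0<\beta\le1/10$, and put $\delta=\eta^{1-\beta}$. Let $\gamma$ be a smooth closed curve of unit speed. A time $t$ is regular if $\gamma^{-1}(B(\gamma(t),\delta))$ is covered by $A$ intervals of length at most $10\delta$, on each of which $\dot\gamma$ makes an angle at most $1/10$ with one of $\pm\dot\gam(t)$. We call $\gamma$ a sparse $\eta$-loop if:
\begin{enumerate}
\item[(S1)] its length lies in $[\eta^{-1},\eta^{-3}]$, its geodesic curvature is at most $A\eta$, and its derivatives up to order $5$ are bounded by $A$;
\item[(S2)] all times are regular, except for a set which meets each unit interval in measure at most $\eta^\beta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{cross}
Let $\gamma,\tilde\gamma$ be geodesic arcs of length at most $20$. Consider the times $u$ at which $\gamma(u)$ is within $\rho$ of $\tilde\gamma$, while $\dot\gamma(u)$ is at distance at least $\theta$ from the tangent lifts of both orientations of $\tilde\gamma$. They form a set of diameter at most $C\rho/\theta$.
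\end{lemma}
\begin{proof}
If $u,u'$ are two such times, then $\gamma|_{[u,u']}$ and a subarc of $\tilde\gamma$ have $\rho$-close endpoints. Their tangent vectors therefore differ by at most $C\rho/|u-u'|$.
\end{proof}

\section{Tame orbits}

A point $x\in S$ is \emph{$(t,K)$-tame} if $\|D\varphi_u(x)\|\le K$ for $0\le u\le t$. Along tame orbits errors grow only polynomially in $K$.

\begin{lemma}\label{stab}
Let $F_j,F_j'$, $1\le j\le k\le K$, be diffeomorphisms of $S$ with $C^2$ norms at most $C$. Assume that the $F_j$ preserve $m$ and that $\|D(F_j\cdots F_1)(x)\|\le K$ for all $j$. Suppose that $\dist(x,x')$ and the $C^1$ distances between $F_j$ and $F_j'$ are at most $\tau\le K^{-c}$. Then the values and the derivatives of $F_j\cdots F_1$ at $x$ and of $F_j'\cdots F_1'$ at $x'$ differ by at most $K^c\tau$.
\end{lemma}
\begin{proof}
Since volume is preserved, the derivative from any time $i$ to any time $j$ along the orbit of $x$ has norm at most $CK^{d+1}$. In charts along this orbit, the difference $e_j$ of the two orbits satisfies $e_j=DF_je_{j-1}+O(\tau+|e_{j-1}|^2)$. Variation of constants and induction give $|e_j|\le K^c\tau$. The derivatives of the individual maps then differ by at most $K^c\tau$, and the same argument applies to their products.
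\end{proof}

We apply the lemma to flows by cutting time into bounded pieces. Taking $F_j'=F_j$, we see that the composition differs from its linear part at $x$ by $O(K^c\dist(x,x')^2)$. Another consequence is that
\begin{equation}\label{flip}
\dist(\varphi_tx,-x)\ge K^{-c}\quad\text{if $x$ is $(t,K)$-tame and $t\le K$.}
\end{equation}
Indeed, otherwise we could apply $\varphi_{-t/2}$ and find that $\varphi_{t/2}x$ is close to $-\varphi_{t/2}x$.

Let $Z(K,\rho)$ be the set of $x$ such that, for some $t\in[1,K]$, the point $x$ is $(t,K)$-tame and $\dist(\varphi_tx,x)\le\rho$.

\begin{prop}\label{tame}
There is $a=a(n)$ such that for every large $K$ there is a smooth metric $g=e^ug_0$ with $\|u\|_{C^{10}}\le1/K$ for which
$$m(Z(K,\rho))\le K^a\rho^d\quad\text{for all }\rho>0.$$
\end{prop}

The proof is given in the appendix.

\section{Random loops}

\begin{prop}\label{loops}
There are $\beta=\beta(n)>0$ and $A$ such that for every small $\eta$ there is a smooth metric $g=e^ug_0$, with $\|u\|_{C^{10}}\le\eta^\beta$, which has a sparse $\eta$-loop. As $\eta\to0$, the measures of these loops converge to the Liouville measure of $g_0$.
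\end{prop}

Let $\kappa>0$ be sufficiently small in terms of $n$. Put
\begin{gather*}
K_0=\eta^{-\kappa},\qquad \Lambda=K_0^3,\qquad K=\Lambda^{d+3},\qquad \beta=\kappa/(20d),\\
\delta=\eta^{1-\beta},\qquad\theta=\eta^{1-10\beta},\qquad T=\lceil\eta^{-2-\beta}\rceil .
\end{gather*}
Thus any given power $K^c$ is a small power of $1/\eta$. Let $g$ be the metric of Proposition \ref{tame}.

Choose finitely many $m$-preserving vector fields $Z_i$ which span $TS$. They can be chosen with uniform bounds, by rescaling such fields for $g_0$ by the ratio of the Liouville densities. Let $\vartheta_v$ be the time-one map of $\sum v_iZ_i$. Define a Markov chain by
$$X_k=\vartheta_{v_k}(\varphi_{t_k}X_{k-1}),$$
where $X_0$ has law $m$, the $t_k$ are uniform in $[1,2]$, the $v_k$ are uniform in $\{|v|\le\eta\}$, and all are independent. The chain is stationary.

For $v$ uniform in $\{|v|\le t\}$ and functions $f$ on $S$, put
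$$S_tf=\mathbf E(f\circ\vartheta_v),\qquad \E_t(f)=\mathbf E\|f\circ\vartheta_v-f\|^2,\qquad\E=\E_\eta .$$
Unmarked norms in this section are in $L^2(m)$. The transition operator is $P=\A S_\eta$, where $\A f=\int_1^2f\circ\varphi_u\,du$.

For $t$ below a fixed constant, $v\mapsto\vartheta_vx$ is uniformly a submersion. So $S_t$ has a symmetric kernel which is at most $Ct^{-d-1}$, vanishes at distances above $Ct$, and is at least $C^{-1}t^{-d-1}$ at distances below $t/C$. Since $\vartheta_{jv}=\vartheta_v^j$, we have $\E_{jt}\le j^2\E_t$ for integers $j\ge1$. Comparing the kernel of $S_\eta^2$ with that of $S_{\eta/j}$, for a large fixed $j$, we get
\begin{equation}\label{dir}
\|f\|^2-\|S_\eta f\|^2\ge C^{-1}\E(f),\qquad \|f-S_{j\eta}f\|^2\le j^2\E(f)\quad(j\ge1).
\end{equation}

\begin{lemma}\label{nash}
The kernel of $P^k$ is at most $C(\eta^{-d}k^{-d/2}+1)$. If $\int f\,dm=0$, then $\|Pf\|\le(1-\eta^2/C)\|f\|$.
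\end{lemma}
\begin{proof}
Averaging along the flow shows that the kernel of $\A S_t$ is at most $Ct^{-d}$. Let $\|f\|_{L^1}\le1$ and $a_k=\|P^kf\|^2$. By \eqref{dir}, as long as $j\eta$ is below a fixed constant,
$$a_{k+1}\le Cj^2(a_k-a_{k+1})+C(j\eta)^{-d}.$$
We have $a_1\le C\eta^{-d}$. Induction on $j=1,2,4,\dots$ gives $a_k\le C(j\eta)^{-d}$ for $k\ge Cj^2$. The same bound holds for $\A^*S_\eta$, and hence for $P^*$. Composing the resulting $L^1\to L^2$ and $L^2\to L^\infty$ bounds proves the first claim.

Since $S$ is connected, $\|f\|^2\le C\E_t(f)$ for $f$ of mean zero and $t$ of a fixed size. Hence $\|f\|^2\le C\eta^{-2}\E(f)$, and \eqref{dir} gives the second claim.
\end{proof}

Let $U_\ell(x,\rho)$ be the $\rho$-neighborhood of the two arcs $\pm\varphi_{[-\ell,\ell]}x$. We first bound the number of nearly parallel returns.

\begin{lemma}\label{parallel}
There is $A_0$ such that, for any fixed $C_0$, the following holds with probability tending to $1$. For every $x\in S$, at most $A_0$ indices $k\le T$ satisfy $X_k\in U_7(x,C_0\theta)$.
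\end{lemma}
\begin{proof}
Let $Z=Z(K,K^c\eta)$. By Proposition \ref{tame}, the chain meets $Z$ before time $T$ with probability at most $(T+1)K^{a+cd}\eta^d$. This tends to $0$.

We claim that for the chain started at any $x\notin Z$,
\begin{equation}\label{return}
\mathbf P\big(X_k\in U\text{ for some }50\le k\le T\big)\le CK_0^{-1/2},\qquad U=U_{30}(x,C\theta).
\end{equation}
We have $m(U)\le C\theta^d$ and $(\theta/\eta)^d=K_0^{1/2}$. By Lemma \ref{nash}, the indices $k>K_0$ contribute at most $CK_0^{-1/2}+CT\theta^d\le CK_0^{-1/2}$.

Let $k\le K_0$. Write $F_j=\vartheta_{v_j}\varphi_{t_j}$, and let $D_i$ be the derivative of $F_k\cdots F_{i+1}$ at $X_i$.

Suppose first that $\|D_i\|\le\Lambda$ for all $i\ge1$. Then all partial compositions have derivative at most $C\Lambda^{d+1}$. By Lemma \ref{stab}, the true orbit of $x$ is tame with constant $K$ and follows the chain within $K^c\eta$. If $X_k\in U$, this orbit comes within $K^c\eta$ of $x$ or $-x$ at a time in $[1,K]$. This contradicts $x\notin Z$ or \eqref{flip}.

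Otherwise there is a largest $i\ge1$ with $\|D_i\|>\Lambda$. Fix all random variables except $v_i$. Then $X_i$ ranges over a ball of radius $C\eta$, with density at most $C\eta^{-d-1}$. Suppose that for one value $y$ of $X_i$, the index $i$ is the largest one and $X_k\in U$. The partial compositions from time $i$ have derivative at most $K$. So, by Lemma \ref{stab}, on the whole ball $X_k$ is an affine function of $X_i$ with linear part $D_i$, up to an error $K^c\eta^2\le\theta$.

By the same lemma, $D_i$ preserves the contact form up to $K^c\eta$. Thus its component transverse to the flow has norm at least $\Lambda/C$. Near $X_k$, the set $U$ lies within $C\theta$ of one flow line. Hence the values of $X_i$ with $X_k\in U$ lie in a slab of width $C\theta/\Lambda$, which has probability at most $C\theta/(\eta\Lambda)$. Summing over $i$ and $k$ proves \eqref{return}.

Let $p=\lceil7/\kappa\rceil$. Suppose that more than $50(p+1)$ indices lie in one set $U_7(x,C_0\theta)$, and let $k_0$ be the first. Define $k_{j+1}$ as the first index $k\ge k_j+50$ with $X_k\in U_{14}(X_{k_0},C\theta)$. Then $k_p\le T$, and each $X_{k_{j+1}}$ lies in $U_{30}(X_{k_j},C\theta)$, for a larger $C$. By the strong Markov property and \eqref{return}, the probability that this happens for some $k_0$, with the chain avoiding $Z$, is at most $(T+1)(CK_0^{-1/2})^p\to0$.
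\end{proof}

Next we bound the transverse crossings. For $z\in S$ put
$$N_z=\{y\notin U_4(z,\theta):\dist(\pi y,\pi\varphi_{[-3,3]}z)\le5\delta\},\qquad V_z(x)=\int_0^2\mathbf 1_{N_z}(\varphi_ux)\,du.$$

\begin{lemma}\label{transverse}
For each $z$, we have $\sum_{k\le T}V_z(X_k)\le\eta^{2\beta}$ with probability at least $1-\exp(-\eta^{-\beta})$.
\end{lemma}
\begin{proof}
Write $V=V_z$. By Lemma \ref{cross}, $V\le C\delta/\theta$. Consider a ball $B(x,\rho)$ with $\rho\ge\delta$. For each $u$, the proportion of this ball which $\varphi_u$ maps into $N_z$ is at most $C(\delta/\rho)^{n-1}$. By Lemma \ref{cross}, it vanishes outside a set of $u$ of measure $C\rho/\theta$. Since $n\ge4$, for all $\rho$ we obtain
\begin{equation}\label{mean}
\text{the mean of $V$ on a ball of radius $\rho$ is at most }C\delta^3/(\theta\rho^2).
\end{equation}

Put $R_0=I$ and $R_{j+1}=R_jS_{2^j\eta}$, and stop at the index $J\le CL$ for which $2^J\eta$ has a fixed size. Then
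$$f=\sum_{j<J}R_j(I-S_{2^j\eta})f+R_Jf.$$
By Jensen's inequality, $\int V(R_jh)^2\le\sup(R_j^*V)\|h\|^2$. By \eqref{mean}, $\sup R_j^*V\le C\delta^3/(\theta4^j\eta^2)$. Together with \eqref{dir} this gives
\begin{equation}\label{hardy}
\int Vf^2\,dm\le CL^2\frac{\delta^3}{\theta\eta^2}\E(f)+C\frac{\delta^3}{\theta}\|f\|^2.
\end{equation}

Let $\lambda=\theta\eta^2/(\delta^3L^3)$, so that $\lambda V\le1$. Apply \eqref{hardy} to $S_\eta f$, using $\E(S_\eta f)\le9\E(f)$ and \eqref{dir}. We get
$$\|e^{\lambda V}S_\eta f\|^2\le\|S_\eta f\|^2+C\lambda\int V(S_\eta f)^2\le(1+\eta^2)\|f\|^2.$$
Consequently
$$\mathbf E\exp\Big(\lambda\sum_{k=1}^TV(X_k)\Big)\le\|Pe^{\lambda V}\|^T\le e^{T\eta^2}.$$
Outside an event of probability $e^{-T\eta^2}$, the sum is therefore at most $2T\eta^2/\lambda\le CL^3\eta^{6\beta}$. The term $k=0$ is at most $C\eta^{9\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loops}]
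With probability tending to $1$, a path $X_0,\dots,X_T$ has three properties. It satisfies Lemma \ref{parallel}. It satisfies Lemma \ref{transverse} for all $z$ in an $\eta$-net of $S$. Finally, normalized time on its segments $\varphi_{[0,t_{k+1}]}X_k$ is $o(1)$-close to $m$. The last property follows from a variance estimate, because $T\eta^2\to\infty$ and $P$ has spectral gap at least $\eta^2/C$.

By Lemma \ref{nash}, the density of $(X_0,X_T)$ tends to $1$ uniformly. So the endpoints of such paths cover more than half of $S\times S$. In particular, there are $x,y$ with one such path from $x$ to $y$ and another from $y$ to $x$. Concatenate them, and smooth each jump by interpolating with a cutoff over time $1/2$. This gives a closed curve $\gamma$ which satisfies (S1), and whose tangent lift is $C\eta$-close to the segments.

It remains to check (S2). Let $J$ be a unit interval, and let $z$ be a net point within $\eta$ of $\dot\gamma(J)$. Call $t\in J$ exceptional if there is $t'$ with $\gamma(t')\in B(\gamma(t),2\delta)$ and $\dot\gamma(t')\notin U_4(z,3\theta)$. In that case, near $t'$, one of the segments spends time at least $\delta$ in $N_z$. For a $20\delta$-separated set of exceptional times these pieces are disjoint. Hence the exceptional times have measure at most $C\eta^{2\beta}\le\eta^\beta$.

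If $t$ is not exceptional, every passage of $\gamma$ through $B(\gamma(t),\delta)$ has direction within $C\theta$ of $\pm\dot\gamma(t)$. It comes from a segment with $X_k\in U_7(z,C\theta)$. There are at most $2A_0$ such segments, so $t$ is regular.
\end{proof}

\section{Shadowing}

\begin{prop}\label{shadow}
Fix $A$ and $\beta$, and let $0<\alpha\le\beta/100$. For small $\eta$, let $\gamma$ be a sparse $\eta$-loop of an admissible metric $g$. Then there is a smooth function $\psi$ with $\|\psi\|_{C^{2,\alpha}}\le\eta^{\beta/20}$ such that $(1+\psi)^2g$ has a closed geodesic which is $\eta^{1/2}$-close to $\gamma$ in $C^1$.
\end{prop}

In this section constants may depend on $A$ and $\beta$. Put
$$\varepsilon=\eta^{\beta/8},\qquad\eta_1=\eta^{1-3\beta/8},\qquad\varrho=\eta^{1-\beta/2}.$$
Thus $\eta_1\ll\varrho\ll\delta$.

The \emph{graph} of a normal field $\xi$ along $\gamma$ is the curve $\gamma_\xi(t)=\exp_{\gamma(t)}\xi(t)$. Its length in the metric $(1+\psi)^2g$ is
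$$\int(1+\psi(\gamma_\xi))F(t,\xi,\xi')\,dt,\qquad F(t,y,p)=1+\tfrac12|p|^2+O(\eta|y|+|y|^2+|p|^3).$$
Note that this is affine in $\psi$. The geodesic equation has the form $\xi''=\Phi_\psi(t,\xi,\xi')$, where $\Phi_\psi$ is uniformly Lipschitz in $(\xi,\xi')$ if $\|\psi\|_{C^2}\le1$. We call $\xi''-\Phi_\psi(t,\xi,\xi')$ the \emph{defect} of $\xi$.

\begin{lemma}\label{local}
Let $\psi$ be smooth, with $\|\psi\|_{C^1}\le C\eta_1$ and $|D^2\psi|\le\varepsilon L^C$. Let $\xi^0$ be an $H^2$ normal field with $\|\xi^0\|_{C^1}\le C\eta_1$. Let $Y$ be the union of its graph and of finitely many graphs over intervals with the same $C^1$ bound, at most three of these intervals meeting any interval of length $10\delta$.

Let $I$ be an interval of length at least $1$, or the whole circle. Suppose that the defect of $\xi^0$ is at most $e$ in $L^2(I)$, where
$$e\le C\eta^{1-\beta/4},\qquad \sigma:=e|I|^{-1/2}\ge\eta^7,\qquad e|I|^{1/2}\le\eta^{1/2}.$$
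Then there are a smooth function $\psi'$ and $\zeta\in H^1_0(I)$ with the following properties.
\begin{enumerate}
\item[(a)] The graph of $\xi^0+\zeta$ over $I$ is a geodesic of $(1+\psi+\psi')^2g$. Moreover $\|\zeta\|_{H^1}\le r:=Ce/\varepsilon$ and $\|\zeta\|_{C^1}\le C\eta_1$.
\item[(b)] The function $\psi'$ vanishes near $Y$. It is supported within $4\varrho$ of the points $\gamma(t)$ with $t\in I$ regular.
\item[(c)] We have $\|\psi'\|_{C^1}\le r$, $|D^3\psi'|\le\varepsilon L^C\eta^{-7}$, and
$$|D^2\psi'(x)|\le CL\max\Big(\varepsilon,\sup_{B(x,10\varrho)}|D^2\psi|\Big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The functional.} Let $F_2$ be the second order Taylor polynomial of $F$ at $(y,p)=(0,0)$. Put $\tilde F=F_2+\chi(p\eta^{-1/2})(F-F_2)$, where $\chi$ is a cutoff equal to $1$ on the unit ball. For $|y|\le\eta^{1/2}$, the Hessians of $\tilde F$ and $F_2$ differ by $O(\eta^{1/2})$, and $\tilde F\ge(1+|p|^2)/C$.

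Let $W(\zeta)$ be the value of $\int_I(1+\psi)\tilde F\,dt$ at $\xi^0+\zeta$, minus its value at $\xi^0$. Let $Q$ be the quadratic part of $\int_IF_2\,dt$. Then $Q(\zeta)\ge\frac14\|\zeta'\|_{L^2}^2-C\|\zeta\|_{L^2}^2$. Put $h(t)=\sup_{B(\gamma(t),3\varrho)}|D^2\psi|$. For $|\zeta|\le\varrho$, Taylor's formula gives
$$|W(\zeta)-Q(\zeta)|\le Ce\|\zeta\|_{L^2}+C\int_Ih|\zeta|^2+C\eta^{1/2}\|\zeta\|_{H^1}^2.$$

Choose large constants $C_1,C_2,C_3$ in this order, and put
$$w=\max(\varepsilon,C_1h),\quad\|\zeta\|_w^2=\int_Iw|\zeta|^2,\quad\rho=C_2e/\sqrt\varepsilon,\quad r=C_3\rho/\sqrt\varepsilon.$$
Let $X$ be a finite-dimensional subspace of $H_0^1(I)$, and let
$$\Omega=\{\zeta\in X:\|\zeta\|_w\le2\rho,\ \|\zeta\|_{H^1}\le r\}.$$
Then
\begin{gather}
|W-Q|\le\rho^2/10\quad\text{on }\Omega,\label{WQ}\\
\|\zeta\|_w\le2\rho\ \text{ and }\ Q(\zeta)\le\rho^2\quad\text{imply}\quad\|\zeta\|_{H^1}\le r/2.\label{garding}
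\end{gather}
Note also that $r^2\le\sigma$.

\emph{The perturbations.} For each dyadic $s\in[\sigma,r]$ take a maximal $s/10$-separated set in $M$. Keep those of its points $x$ for which $B(x,3s)$ misses $Y$ and $\dist(x,\gamma(t))\le3\varrho$ for some regular $t\in I$. Let $w_x$ be the supremum of $w(t)$ over these $t$.

Let $\phi_{s,x}\ge0$ be a standard bump function, equal to $1$ on $B(x,s)$ and supported in $B(x,2s)$. For a large constant $\Gamma$, consider the functions
$$\psi'=\sum a_{s,x}s^2\phi_{s,x},\qquad|a_{s,x}|\le\Gamma w_x.$$
There are at most $CL$ scales, with bounded overlap at each scale. So all these functions satisfy (b) and (c). Adding $\psi'$ to $\psi$ adds $\sum a_{s,x}s^2J_{s,x}$ to $W$, where
$$J_{s,x}(\zeta)=\int_I\phi_{s,x}(\gamma_{\xi^0+\zeta})\tilde F\,dt.$$

We claim that one of these functionals on $X$ has a critical point in $\Omega$. Suppose not. At each point of $\Omega$, their differentials form a compact convex set which misses $0$. Separating it from $0$ and using a partition of unity, we find a smooth vector field $V$ near $\Omega$ with
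\begin{equation}\label{lyap}
dW(V)+\Gamma\sum w_xs^2|dJ_{s,x}(V)|<0\quad\text{on }\Omega.
\end{equation}

\emph{The cost of moving.} Let $\zeta_\tau$, $0\le\tau\le\tau_1$, be a flow line of $V$ in $\Omega$. Write $\gamma_\tau$ for the graph of $\xi^0+\zeta_\tau$, and put $\Delta=\zeta_{\tau_1}-\zeta_0$. We show that
\begin{equation}\label{cost}
\|\Delta\|_w^2\le W(\zeta_0)-W(\zeta_{\tau_1})+\rho^2/10.
\end{equation}

Let $t$ be regular and $s\ge\sigma$. Let $D_t$ be the normal disc of radius $2\varrho$ at $\gamma(t)$. Near $D_t$, the set $Y\cup\gamma_0$ consists of at most $5A$ graphs over the intervals of Definition \ref{sparse}. Each of the corresponding fields $\xi$ satisfies
$$|\xi(t')-\xi(t'')|\le C\eta_1|t'-t''|+r|t'-t''|^{1/2}\le|t'-t''|/10+Cr^2.$$
Since $\gamma$ crosses $D_t$ at a large angle on these intervals, and $r^2\le s$, the points of $D_t$ within $10s$ of one such graph form a set of diameter at most $Cs$.

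The path $\tau\mapsto\gamma_\tau(t)$ lies in $D_t$ and has diameter at least $|\Delta(t)|/2$. Let $C_4$ be large, and suppose that $|\Delta(t)|\ge2C_4\sigma$. Choose a dyadic $s$ with $C_4s\le|\Delta(t)|<2C_4s$. Then the above sets cannot cover the path. So some $\gamma_\tau(t)$ is at distance at least $10s$ from $Y\cup\gamma_0$.

Assign to $t$ a pair $(s,x)$ with $\gamma_\tau(t)\in B(x,s/2)$. This pair belongs to our family, and $w_x\ge w(t)$. We have $J_{s,x}(\zeta_0)=0$. On the other hand $J_{s,x}(\zeta_\tau)\ge s/C$, because $\gamma_\tau$ must leave $B(x,s)$. Thus $J_{s,x}$ has total variation at least $s/C$ along the flow line.

The times assigned to a given pair lie in at most $A$ intervals of length $Cs$, since their normal discs meet $B(x,s)$. Integrating \eqref{lyap}, with $\Gamma$ large, we see that the integral of $w|\Delta|^2$ over all assigned times is at most $W(\zeta_0)-W(\zeta_{\tau_1})$.

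The remaining regular times contribute at most $C\sigma^2|I|=Ce^2$. By (S2) and the Sobolev inequality on unit intervals, the other times contribute at most $\varepsilon L^C\eta^\beta r^2$. Both quantities are $o(\rho^2)$. This proves \eqref{cost}.

\emph{The contradiction.} Split $X=X^-\oplus X^+$ orthogonally for $\|\cdot\|_w$, with $Q\le0$ on $X^-$ and $Q\ge0$ on $X^+$. Let $B$ be the ball $\|\zeta\|_w\le\rho$ in $X^-$. By \eqref{garding} and \eqref{WQ}, $B\subset\Omega$ and $W\le\rho^2/10$ on $B$.

Flow each $\zeta\in B$ along $V$ until $W\le-\rho^2/5$. By \eqref{cost} it moves by less than $\rho$. By \eqref{WQ} and \eqref{garding} it therefore never reaches the boundary of $\Omega$. Since $dW(V)<0$ on the compact set $\Omega$, the endpoint $\Theta(\zeta)$ exists and depends continuously on $\zeta$.

Let $\Pi$ be the projection to $X^-$. The map $\zeta\mapsto\Pi(\zeta-\Theta(\zeta))$ sends $B$ to itself. At a Brouwer fixed point we have $\Theta(\zeta)\in X^+$. Then $W(\Theta(\zeta))\ge-\rho^2/10$ by \eqref{WQ}, a contradiction. The claim follows.

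\emph{Passing to the limit.} Let $X$ run through an increasing sequence with dense union. Along a subsequence, the coefficients $a_{s,x}$ converge, and the critical points converge uniformly and weakly in $H^1$ to some $\zeta$. Test the critical point equation against the difference between the critical point and the projection of $\zeta$ to $X$. Since $\tilde F$ is uniformly convex in $p$, the convergence is strong. Hence $\zeta$ is critical on $H_0^1(I)$.

By the Euler--Lagrange equation, the momentum $(1+\psi+\psi')\tilde F_p$ varies by $O(\eta_1)$ on each unit interval. Its $L^2$ norm there is also $O(\eta_1)$. So $|(\xi^0+\zeta)'|\le C\eta_1$. In this range $\tilde F=F$, which gives (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{shadow}]
Put $N=\eta^{-\beta/2}$. Divide the circle into blocks with lengths in $[N,2N]$, and call the union of two consecutive blocks a \emph{window}. We start with $\psi=0$ and $\xi^0=0$. The $L^2$ defect on each window is then at most $e=C\eta^{1-\beta/4}$.

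One \emph{round} of the construction is as follows. Apply Lemma \ref{local} to the windows one after another, with the same $\xi^0$, adding $\psi'$ to $\psi$ each time. Include in $Y$ the geodesics already found in this round. By (b), these remain geodesics, and the defect of $\xi^0$ does not change.

At the end of the round we have two solutions of the same geodesic equation over each block. Their difference is at most $Ce/\varepsilon$ in $H^1$. So on some unit interval of the block it is at most $Ce/(\varepsilon\sqrt N)$ in $H^1$. Pass from one solution to the other by a cutoff on that interval. The resulting closed graph is the new $\xi^0$. Its defect on each window is at most
$$Ce/(\varepsilon\sqrt N)=C\eta^{\beta/8}e\le\eta^{\beta/10}e.$$

After a bounded number of rounds we reach a bound $e\in[\eta^6,\eta^5]$. The defect on the whole circle is then at most $\eta^3$. A last application of Lemma \ref{local}, to the whole circle with $e=\eta^3$, gives a closed geodesic.

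We must check that the hypotheses on $\psi$ persist. Fix a regular time $t$. Only a bounded number $k_0$ of steps, over all rounds, use a window whose arc meets $B(\gamma(t),\delta)$. The other steps do not change $\psi$ on $B(\gamma(t),\delta/2)$. Let $M_j$ be the supremum of $|D^2\psi|$ on the ball of radius $10(k_0+1-j)\varrho$ about $\gamma(t)$, after the $j$-th of these steps. By (c),
$$M_j\le CL\max(\varepsilon,M_{j-1}),\qquad M_0=0.$$
The smallest of these balls, as $t$ varies, cover the support of $\psi$. Hence at every stage
$$\|\psi\|_{C^1}\le C\eta_1,\qquad|D^2\psi|\le\varepsilon L^C,\qquad|D^3\psi|\le\varepsilon L^C\eta^{-7}.$$
The $C^1$ norms of the graphs stay $O(\eta_1)$, because the number of rounds is bounded. Finally, interpolation gives $\|\psi\|_{C^{2,\alpha}}\le L^C\eta^{\beta/8-7\alpha}\le\eta^{\beta/20}$.
\end{proof}

\section{Theorem}

\begin{theorem}\label{main}
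For every $n\ge4$ there is $\alpha>0$ with the following property. Let $(M,g_0)$ be a closed connected smooth Riemannian $n$-manifold. Then there are smooth functions $u_j\to0$ in $C^{2,\alpha}$, and closed geodesics $\gamma_j$ of the metrics $e^{u_j}g_0$, whose measures converge to the Liouville measure of $g_0$.
\end{theorem}

The first consequence is the closing lemma in its classical form.

\begin{corollary}\label{closing}
For every unit vector $v$ of $g_0$ there are smooth metrics $g_j\to g_0$ in $C^{2,\alpha}$ for which $v$ is a unit vector tangent to a closed geodesic.
\end{corollary}

As usual for H\"older topologies, we state genericity in the closure of the smooth objects, which is a separable Baire space.

\begin{corollary}\label{generic}
Consider the $C^{2,\alpha}$ closure, within the space of metrics on $M$, either of all smooth metrics or of a smooth conformal class. For a residual set of metrics in this space:
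\begin{enumerate}
\item[(i)] there is a sequence of nondegenerate closed geodesics whose measures converge to the Liouville measure;
\item[(ii)] periodic vectors are dense in the unit tangent bundle;
\item[(iii)] the geodesic flow has a dense orbit.
\end{enumerate}
The same holds in the $C^2$ topology.
\end{corollary}

Theorem \ref{main} also applies to a mechanical system $\frac12|\dot x|^2+U(x)$ on an energy level $E>\max U$. Its trajectories are the geodesics of $(E-U)g_0$, so a conformal change amounts to a change of the potential alone.

The assumption $n\ge4$ is essential for us in \eqref{mean}. For $n=3$ a curve of length $\eta^{-2}$ can be $\eta$-dense in $M$, and then there is no room for the perturbations of \S5.

\section{Proof of Theorem \ref{main}}

Let $\beta$ be as in Proposition \ref{loops}, and put $\alpha=\beta/100$. For small $\eta$, that proposition gives an admissible metric $g$ and a sparse $\eta$-loop $\gamma$. Proposition \ref{shadow} gives a closed geodesic of $(1+\psi)^2g$ which is $\eta^{1/2}$-close to $\gamma$ in $C^1$. As $\eta\to0$, the total conformal factor tends to $1$ in $C^{2,\alpha}$. The measures of the geodesics have the same limit as those of the loops. \qed

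\begin{proof}[Proof of Corollary \ref{closing}]
The geodesics $\gamma_j$ have unit tangent vectors $v_j\to v$. Choose diffeomorphisms $h_j\to\mathrm{id}$ in $C^\infty$ with $Dh_j(v)=v_j$, and put $g_j=h_j^*(e^{u_j}g_0)$. This last step is also used in \cite{LU}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Fix a distance for the weak topology on measures. Let $O_k$ be the set of metrics which have a nondegenerate closed geodesic whose measure is at distance less than $1/k$ from the Liouville measure. This set is open, even in $C^2$.

It is dense by Theorem \ref{main}, because a prime closed geodesic can be made nondegenerate by a small conformal change. Indeed, on an arc without self-intersections, take a change which vanishes to first order along the geodesic and has positive normal Hessian. It strictly increases the zero eigenvalues of the index form.

The metrics in $\bigcap O_k$ satisfy (i), and hence (ii). Any two nonempty open subsets of $S$ are met by one closed orbit, which gives (iii).
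\end{proof}

\appendix
\section{Proof of Proposition \ref{tame}}

Call $x$ \emph{$(s,l)$-simple} if $\dist(\varphi_ux,\varphi_{u'}x)\ge s$ whenever $0\le u<u'\le l$ and $1\le u'-u\le l-1$. The first lemma says that a tame return covers a simple one, with a large gap between the two scales involved.

\begin{lemma}\label{scales}
Let $J=2d+5$. Let $s_1,\dots,s_J$ be positive, with $s_1$ and all ratios $s_{j+1}/s_j$ below a sufficiently high power of $1/K$. Let $x$ be $(t,K)$-tame, with $1\le t\le K$ and $\dist(\varphi_tx,x)\le s_J$. Then there are $j\le J-2$ and $l=t/k\ge1$, with $k$ an integer, such that $x$ is $(K^{-c}s_j,l)$-simple and $\dist(\varphi_lx,x)\le K^cs_{j+1}$.
\end{lemma}
\begin{proof}
Write $x_u=\varphi_ux$ for $u\in\R/t\Z$, using representatives in $[0,t)$. Put $D(l)=\dist(x_l,x_0)$. By Lemma \ref{stab}, for all $u$,
\begin{equation}\label{shift}
\dist(x_{u+l},x_u)\le K^c(D(l)+s_J),\qquad D(l)\le K^c(\dist(x_{u+l},x_u)+s_J).
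\end{equation}

Suppose that $D(l)\le s$, where $s_J\le s\le s_1$. By the pigeonhole principle, $kl=u$ for some $1\le k\le K+1$ and $|u|\le1$. Then $D(u)\le K^cs$, so $|u|\le K^cs$. Thus $l$ is within $K^cs$ of an element of order at most $K+1$.

Let $H_j$ be the subgroup generated by the elements of order at most $K+1$ with $D\le s_j$. Every element of $H_j$ is a sum of at most $K^c$ generators. So $D\le K^cs_j$ on $H_j$. It follows that $H_j$ has no nonzero element with $|u|\le1$: such an element would be tiny, and one of its multiples would have size about $1/2$.

If $H_j=H_{j+1}$ for some $j\le J-2$, take $k=|H_j|$. The last two paragraphs and \eqref{shift} give the conclusion.

Otherwise, for each $i=1,3,\dots,2d+3$ there is $l_i\in H_i$ with $s_{i+1}<D(l_i)\le s_i$. In a chart at $x$, put $w_i=x_{l_i}-x_0$ and $e_i=w_i/|w_i|$. Let $\Pi_j$ be the average of $D\varphi_h(x)$ over $h\in H_j$. By Lemma \ref{stab},
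$$\Pi_jw_i=\frac1{|H_j|}\sum_{h\in H_j}(x_{l_i+h}-x_h)+O\big(K^c(|w_i|^2+s_J)\big).$$
For $i\ge j$ the sum is zero. For $i\le j-2$ the average is $w_i+O(K^cs_j)$. Hence $(\Pi_{i+2}-\Pi_i)e_{i'}$ equals $e_i+o(1)$ if $i'=i$, and $o(1)$ otherwise. So the $d+2$ vectors $e_i$ are independent. This is impossible in dimension $d+1$.
\end{proof}

If $\varphi_tx$ is close to $x$, let $P_t(x)$ be the map induced by $D\varphi_t(x)$ transversally to the flow, viewed in a chart as an endomorphism of $\R^d$.

\begin{lemma}\label{onescale}
There is $q=q(n)$ such that the following holds for every sufficiently large $p=p(n)$. Let $g$ be admissible, let $K$ be large and let $s\le K^{-p}$. Then there is a conformal metric $g'$, $s$-close to $g$ in $C^{10}$, with this property. If $x$ is $(t,2K)$-tame for $g'$, where $t=kl\le K$, $k$ is an integer and $l\ge1$, and if $x$ is $(s,l)$-simple with $\dist(\varphi_lx,x)\le s^p$, then
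$$\|(P_t(x)-I)^{-1}\|\le s^{-q}.$$
\end{lemma}
\begin{proof}
We first treat simple returns, and then their iterates.

\emph{Simple returns.} Put $b=s^3$. About each point $\nu$ of a maximal $b/100$-separated set in $M$, take normal coordinates $z$ for $g_0$. Let $E_\nu$ be the space of functions $\chi(|z|/b)R(z/b)$, where $\chi$ is a fixed cutoff and $R$ is a polynomial of degree at most $2$. Choose independent $a_\nu$, uniform in the $\epsilon$-ball of $E_\nu$, and consider the metric $\exp(\sum a_\nu)g$. Here $\epsilon$ will be a high power of $s$, and $\sigma$ below will be a still higher power.

Fix finitely many discs $\Sigma\subset S$, transverse to the flow, such that every orbit meets the middle half of one of them within time $1$. A \emph{candidate} is a point $y$, in a slightly larger part of a disc, with a return time $l\in[1,K+1]$ to that disc, such that $y$ is $(l,K^2)$-tame and $(s^2,l)$-simple and returns within $\sigma^2$ of itself. Let $G(y,a)$ be the return point minus $y$. Call a candidate \emph{bad} if $\partial_yG$ has a singular value at most $\sigma$.

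Fix a $\sigma$-ball in a disc, and an interval of return times of small fixed length. Suppose that they contain a candidate for some value of $a$. By Lemma \ref{stab}, $G$ is then defined on this ball for all $a$, and its first two derivatives are at most $s^{-c}$.

By simplicity, \eqref{flip} and Lemma \ref{cross}, some point of the geodesic of the candidate is at distance at least $s^2/(CK)\gg b$ from its other passages. So there is $\nu$ whose ball is crossed exactly once, and near its center. The first variation of the geodesic in the direction $\psi\in E_\nu$ solves the Jacobi equation with forcing term $\frac12\nabla^\perp\psi$.

Let $v$ be the direction of the chord, $z_0$ its point nearest to $\nu$, and $e\perp v$. Take
$$\psi=b^{-1}\chi(|z|/b)\langle z-z_0,e\rangle\big(k_0+k_1\langle z-z_0,v\rangle/b\big).$$
At the point $z_0+uv$ the forcing is $\frac1{2b}\chi\cdot(k_0+k_1u/b)e$, up to a relative error $O(b)$. Its zeroth and first moments in $u$ can be prescribed by the choice of $k_0,k_1$. These moments determine the changes of direction and position on leaving the ball. By tameness, $\partial_{a_\nu}G$ is therefore onto, with a right inverse of norm at most $s^{-c}$.

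Choose a $d$-dimensional subspace of $E_\nu$ on which $\partial_{a_\nu}G$ has this inverse. For $\epsilon$ small, this derivative is almost constant over all $y$ and $a$ under consideration. Take a slice of the parameter space parallel to this subspace. If $(y,a)$ and $(y',a')$ are bad candidates in the slice, then $|a-a'|\le s^{-c}\sigma$, and so
$$\partial_aG\,(a'-a)+\partial_yG\,(y'-y)=O(s^{-c}\sigma^2).$$
Since $\partial_yG$ has a singular value at most $\sigma$, the bad parameters in the slice have volume at most $s^{-c}\sigma^{d+1}$. There are $CK\sigma^{-d}$ choices of ball and time interval. Thus a bad candidate exists with probability at most $s^{-c}\epsilon^{-d}\sigma<1$. Fix a metric $g_1$ without bad candidates.

\emph{Iterates.} By Newton's method, each candidate of $g_1$ with $|G|\le\sigma^3$ is within $2\sigma^2$ of a closed geodesic, at which $\|(\partial_yG)^{-1}\|\le2/\sigma$. Let $\gamma_i$ be the unoriented closed geodesics obtained in this way.

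Their tangent lifts are $\sigma^3$-separated. Indeed, if two of them come that close, the longer one follows the shorter for a period. Simplicity forces the periods to be nearly equal, and the bound on $(\partial_yG)^{-1}$ forces the geodesics to coincide. In particular there are at most $\sigma^{-c}$ of them. By Lemma \ref{cross}, we can choose disjoint balls of radius $b_1=\sigma^c$, one centered on each $\gamma_i$, which meet no other passage of any of these geodesics.

In the $i$-th ball, multiply the metric by $e^{\lambda_i\psi_i}$. Here $\psi_i$ is a cutoff times the squared coordinate distance from $\gamma_i$ along a family of transverse coordinate planes. Each $\gamma_i$ remains a geodesic. We take $\lambda_i\in[0,\epsilon_1]$, where $\epsilon_1$ is a high power of $\sigma$. The change of metric is then at most $\sigma^4$ in $C^{10}$.

Consider an iterate of $\gamma_i$ which has length at most $K+1$ and is tame with constant $K^2$. Its index operator on periodic normal fields changes by $\lambda_i$ times a nonnegative potential. This potential is bounded below on an arc of length $b_1/C$. At most $CK$ eigenvalues are below $1$, and each is nondecreasing in $\lambda_i$.

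An eigenfield with eigenvalue $|\mu|\le\epsilon_1$ is almost a Jacobi field. By tameness, its position and derivative at the center of the ball have size at least $K^{-c}$ times its $L^2$ norm. So the arc carries a proportion at least $K^{-c}b_1^3$ of its squared norm. Hence $d\mu/d\lambda_i\ge K^{-c}b_1^3$ while $|\mu|\le\epsilon_1$.

It follows that the values of $\lambda_i$ for which some such iterate has an eigenvalue in $[-\sigma_1,\sigma_1]$ have measure at most $K^cb_1^{-3}\sigma_1$. For $\sigma_1$ a high power of $\sigma$, we can choose $\lambda_i$ outside this set. This defines $g'$.

The linearized return map $P$ of each such iterate now satisfies $\|(P-I)^{-1}\|\le C/\sigma_1$. To see this, cut off the Jacobi field with initial data $v$ over the last unit of time so as to make it periodic. The index operator sends the result to a field of norm at most $C|Pv-v|$.

Finally, let $x$ be as in the statement. By Lemma \ref{stab}, its orbit is close to a candidate for $g_1$ with $|G|\le\sigma^3$, and hence to some $\gamma_i$. The simple return map of $\gamma_i$ for $g'$ still has $\|(\partial_yG)^{-1}\|\le4/\sigma$. So $x$ is within $\sigma^{-c}s^p$ of $\gamma_i$. For $p$ large, the $k$-th iterate of $\gamma_i$ is tame with constant $K^2$, and its linearized return map is $o(\sigma_1)$-close to $P_t(x)$. The lemma follows.
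\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
Let $s_1$ be a high power of $1/K$. With $c$ as in Lemma \ref{scales}, put $s_j'=K^{-c}s_j/2$ and $s_{j+1}=(s_j')^{2p}$. Starting from $g_0$, apply Lemma \ref{onescale} successively with $s=s_1',\dots,s_{J-2}'$. Let $g$ be the final metric. It is $1/K$-close to $g_0$, and $Cs_{j+1}$-close to the metric obtained at step $j$.

Suppose that $x$ is $(t,K)$-tame for $g$, with $1\le t\le K$ and $\dist(\varphi_tx,x)\le s_J$. Lemma \ref{scales} provides an index $j$. By Lemma \ref{stab}, $x$ satisfies the hypotheses of Lemma \ref{onescale} for the metric of step $j$, and the conclusion transfers back to $g$. Hence
$$\|(P_t(x)-I)^{-1}\|\le K^c.$$

It follows that the map $(y,t')\mapsto\varphi_{t'}y-y$ contracts distances by a factor at most $K^c$, when $y$ ranges over a transverse disc at $x$ and $t'$ over an interval about $t$, both of radius a sufficiently high power of $1/K$. So the points of this disc which return within $C\rho$, at a time in this interval, form a set of diameter at most $K^c\rho$. The flow box over this set has measure at most $K^c\rho^d$.

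For $\rho\le s_J$, the pairs $(x,t)$ which define $Z(K,\rho)$ are covered by $K^c$ such boxes and intervals. This proves the estimate for $\rho\le s_J$. For $\rho>s_J$ it is trivial once $a$ is large.
\end{proof}

\end{document}
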